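\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\Er}{\mathcal{E}}
\newcommand{\TT}{\mathcal{T}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Jeffery's law in Navier--Stokes flows]{Jeffery's law for a small rigid particle in finite energy Navier--Stokes flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jeffery's law gives the angular velocity of a small particle in terms of the velocity gradient of the surrounding fluid. For a sphere it predicts half the vorticity. The classical derivation discards all inertia. We prove the law for the full Navier--Stokes--rigid body system in two and three dimensions, for particles of any Lipschitz shape and for Leray solutions of arbitrarily large energy. In three dimensions, outside a set of times of small measure, the error is $O(\beta\ep)$, where $\ep$ is the size of the particle and $\beta\geq 1$ bounds its density. This rate is optimal.
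\end{abstract}

\maketitle

\section{Introduction}

\subsection{Equations for a particle in a viscous fluid}
We consider one rigid particle carried by an incompressible fluid of density $1$ and viscosity $\nu>0$. Let $d\in\{2,3\}$ and let $D$ be $\RR^d$ or the torus $\RR^d/(2\pi\mathbb{Z})^d$. Fix $T>0$ and a body force $f\in L^\infty(0,T;H^6(D))$. The shape of the particle is a Lipschitz domain $S$ with connected complement and $\overline S\subset B_{1/2}$. At time $t$ the particle occupies
\[
S_t=h(t)+\ep\,Q(t)S,\qquad Q(t)\in SO(d),
\]
and its angular velocity is the skew matrix $\Omega=Q'Q^{T}$. The density is $\rho=1$ outside $S_t$ and $\rho(t,h+\ep Qy)=\rho_S(y)$ for $y\in S$. Here $\rho_S$ is measurable, may depend on $\ep$, and satisfies
\[
0<\inf\rho_S\leq\rho_S\leq\beta,\qquad \beta\geq1 .
\]
A velocity field is \emph{rigid} on a set if it has the form $b+\Lambda x$ there, with $\Lambda$ skew. The equations of motion are
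\begin{align}
\partial_tu+u\cdot\nabla u+\nabla p&=\nu\Delta u+f,\quad \dv u=0&&\text{in } D\setminus\overline{S_t},\label{ns}\\
u&=h'+\Omega(x-h)&&\text{in }\overline{S_t},\label{rigid}\\
\frac{d}{dt}\int_{S_t}\rho u\cdot\Phi&=\int_{\partial S_t}\Sigma n\cdot\Phi+\int_{S_t}\rho f\cdot\Phi&&\text{for each fixed rigid }\Phi,\label{newton}
\end{align}
where $\Sigma$ is the Newtonian stress and $n$ points into the fluid. Equation \eqref{newton} is the balance of linear and angular momentum.

A \emph{Leray solution} consists of Lipschitz curves $h,Q$ and a solenoidal field $u\in L^\infty(0,T;L^2(D))\cap L^2(0,T;H^1(D))$ which satisfy \eqref{rigid} for a.e.\ $t$ and have the following property. There is a set $\TT\subset[0,T]$ of full measure, containing $0$, such that for all $s<t$ in $\TT$
\begin{gather}
\big[\langle\rho u,\Phi\rangle\big]_s^t=\int_s^t\Big(\langle\rho u,\partial_t\Phi+u\cdot\nabla\Phi\rangle-\nu\langle\nabla u,\nabla\Phi\rangle+\langle\rho f,\Phi\rangle\Big)d\tau,\label{weak}\\
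\Big[\tfrac12\|u\|_\rho^2\Big]_s^t+\nu\int_s^t\|\nabla u\|^2d\tau\leq\int_s^t\langle\rho f,u\rangle\,d\tau .\label{energy}
\end{gather}
Here $\|u\|_\rho^2=\int\rho|u|^2$, and $\Phi\in W^{1,\infty}(s,t;L^2)\cap L^\infty(s,t;H^1)$ is any solenoidal field that is rigid on $S_\tau$ for a.e.\ $\tau$. Section \ref{notation} lists the remaining notation.

In $\RR^2$, for smooth shapes and $H^1$ data, Cumsille and Takahashi \cite{CT} constructed global strong solutions, which satisfy \eqref{energy} with equality. In three dimensions, weak solutions were obtained by Serre \cite{Se} in the whole space and by Feireisl \cite{Fe} in a container. Inequality \eqref{energy} is Leray's strong energy inequality. It passes to any limit of approximate solutions that converge strongly in $L^2((0,T)\times D)$, but existence theorems often record only the case $s=0$. We make it part of the definition, and we point out the results that need only $s=0$.

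\subsection{Physical motivation}
A very small particle should see a linear flow $Gy$ and should feel no inertia. Split the traceless matrix $G$ into its symmetric and skew parts $G^s$ and $G^a$. The skew part rotates fluid and particle together. To describe the response to a traceless symmetric matrix $E$, let $Z[E]$ minimize $\|\nabla Z\|_{L^2(\RR^d)}$ among the solenoidal fields for which $Ey+Z$ is rigid on $S$. Then $Ey+Z[E]$ is the Stokes flow past a particle free of force and torque, and
\begin{equation}\label{cell}
Ey+Z[E](y)=L[E]+B[E]\,y\qquad\text{on }S,
\end{equation}
with $B[E]$ skew and linear in $E$. \emph{Jeffery's law} is the prediction that $\Omega\approx J(Q,G)$, where
\begin{equation}\label{J}
J(Q,G)=G^a+Q\,B[Q^TG^sQ]\,Q^T .
\end{equation}
Jeffery \cite{Je} computed $B$ for ellipsoids, and Bretherton \cite{Br} studied general shapes. For a spheroid of aspect ratio $\kappa$, the law says that the axis $e$ obeys
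\[
e'=G^ae+\frac{\kappa^2-1}{\kappa^2+1}\big(G^se-(e\cdot G^se)e\big).
\]
For a ball, $B=0$ by symmetry, so the angular velocity is half the vorticity. Guterres, Melo, Niche, Perusato and Zingano \cite{GMNPZ} proved that this last relation emerges at large times in micropolar fluids, where a damping term in the model drives it. We ask whether \eqref{J} follows from the equations \eqref{ns}--\eqref{newton} of an actual particle.

Formal expansions in this direction were given by Junk and Illner \cite{JI}, and formal inertial corrections by Einarsson, Candelier, Lundell, Angilella and Mehlig \cite{Ei}. For suspensions in Stokes flow there are rigorous results of H\"ofer, Mecherbet and Schubert \cite{HMS} and of Duerinckx \cite{Du}. With inertia, the limit $\ep\to0$ was studied by Lacave and Takahashi \cite{LT}, He and Iftimie \cite{HI}, and Feireisl, Roy and Zarnescu \cite{FRZ}. They show that $u$ converges to a Navier--Stokes flow without a particle. See You \cite{Yo} and Bravin, Feireisl, Roy and Zarnescu \cite{BFRZ} for recent related work. The closest result to ours is that of Bravin and Ne\v casov\'a \cite{BN}, who proved that the center of a light particle moves, in the limit, with the background flow.

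To our knowledge, the limit of the rotation has remained open. The difficulty is that $\Omega$ is the gradient of $u$ on a set of volume $O(\ep^d)$. The energy bounds it only by $O(\ep^{-d/2})$, and the particle itself changes $\nabla u$ by an amount of order one on that set.

\subsection{Main results}
We set
\[
\vt=\ep\quad(d=3),\qquad \vt=\ep\,|\log\ep|^{1/2}\quad(d=2),
\]
and we assume throughout that $\ep$ is small and $\beta\vt\leq1$. Constants may depend on $d,D,S,\nu,T,f$ and on the parameters indicated. They never depend on $\ep$, $\beta$, $\rho_S$ or the solution.

A \emph{regular flow of size $K$} on $[s,T']$ is a solution $A\in C([s,T'];H^6(D))$ of the Navier--Stokes equations \eqref{ns} in all of $D$, with $\sup\|A\|_{H^6}\leq K$. For any solenoidal field $A$ that is $C^1$ in space, we define the error
\begin{equation}\label{error}
\Er_A(t)=\big|\Omega(t)-J\big(Q(t),\nabla A(t,h(t))\big)\big|+\big|h'(t)-A(t,h(t))\big| .
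\end{equation}

Our first result needs no background flow and no preparation of the data. Fix an even function $\theta\in C_c^\infty(B_1)$ with integral $1$, let $\theta_\lambda=\lambda^{-d}\theta(\cdot/\lambda)$, and let $\bar u=\theta_{\sqrt\ep}*u$ be the velocity averaged at scale $\sqrt\ep$.

\begin{Theorem}\label{main}
Let $E_0>0$ and $0<\delta<T$. There are $\ep_0,C>0$ with the following property. For $\ep\leq\ep_0$ and every Leray solution with $\|u(0)\|_\rho^2\leq E_0$, there is a finite union of intervals $I\subset(0,T)$ such that $|(0,T)\setminus I|\leq\delta$ and
\begin{equation}\label{main1}
\|\Er_{\bar u}\|_{L^2(I)}\leq C\beta\vt .
\end{equation}
Moreover, there is a field $A$, which is a regular flow of size $C$ on each of these intervals, such that
\begin{equation}\label{main2}
\|\Er_A\|_{L^2(I)}+\ep^{-d/2}\|u-A\|_{L^2(I\times D)}\leq C\beta\vt .
\end{equation}
The intervals are taken from a finite family depending only on $E_0$ and $\delta$. If $d=2$, then $I=(\delta,T)$.
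\end{Theorem}

The law therefore holds for a limit flow even when that flow is not known to be smooth.

\begin{Corollary}\label{measure}
Consider a sequence of Leray solutions with bounded initial energies, $\ep\to0$ and $\beta\vt\to0$. If $u\to W$ in $L^2((0,T)\times D)$, then $W(t)\in H^6$ for a.e.\ $t$, and $\Er_W\to0$ in measure on $(0,T)$.
\end{Corollary}

For a prescribed smooth background flow, only an initial layer has to be removed.

\begin{Theorem}\label{smooth}
Let $W$ be a regular flow of size $K$ on $[0,T]$, and let $\eta=\|u(0)-W(0)\|_\rho$. For $\ep\leq\ep_0(K)$, every Leray solution satisfies
\begin{equation}\label{smooth1}
\|\Er_W\|_{L^2(0,T)}\leq C_K\big(\beta\vt+\ep^{-d/2}\eta\big).
\end{equation}
If also $0<\delta<T$ and $\eta\leq\eta_*(K,\delta)$, then
\begin{equation}\label{smooth2}
\|\Er_W\|_{L^2(\delta,T)}\leq C_{K,\delta}\,(\beta\vt+\eta).
\end{equation}
Estimate \eqref{smooth1} uses \eqref{energy} only for $s=0$.
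\end{Theorem}

\begin{Corollary}\label{orbits}
In Theorem \ref{smooth}, let $(X,R)$ solve
\[
X'=W(t,X),\qquad R'=J\big(R,\nabla W(t,X)\big)R,\qquad (X,R)(0)=(h,Q)(0).
\]
If $\ep\to0$, $\beta\vt\to0$ and $\eta=O(\ep^{d/2})$, then $|h-X|+|Q-R|\to0$ uniformly on $[0,T]$. If $\eta=O(\ep^{d/2}\beta\vt)$, this difference is $O(\beta\vt)$.
\end{Corollary}

\begin{Remark}
For bounded $\beta$, the first case allows the particle to be launched with any bounded velocity and with spin of order $1/\ep$. The second allows it to be released at the local fluid velocity with any bounded spin. With a suitable $f$, one can take $W$ to be a steady simple shear in a given ball. This yields Jeffery's periodic orbits for spheroids.
\end{Remark}

Our last result is a lower bound. It uses \eqref{energy} only for $s=0$.

\begin{Theorem}\label{lower}
Let $d=3$ and $S=B_{1/4}$. Let $\rho_S=\beta\geq2$ for $y_1>0$ and $\rho_S=1$ for $y_1<0$. Let $f=\nabla\psi$, where $\psi\in C_c^\infty(B_2)$ equals $x_2$ on $B_1$. There is $c_0>0$ such that, if $\beta\ep\leq c_0$, every Leray solution with $u(0)=0$, $h(0)=0$ and $Q(0)=\mathrm{Id}$ satisfies
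\[
\int_{T/2}^T|\Omega|\,dt\geq c_0\,\beta\ep .
\]
\end{Theorem}

\begin{Remark}
In this example $W=0$ is a regular flow, $\eta=0$, and Jeffery's law predicts $\Omega=0$. So the rate $\beta\ep$ in Theorem \ref{smooth} is optimal, and the law can fail in the limit when $\beta$ is of order $1/\ep$. We do not claim that the logarithm in two dimensions is necessary.
\end{Remark}

\subsection{Sketch of the proof}
We take two ideas from \cite{GMNPZ}. The first is to treat the misalignment as an unknown and to view the system as a Newtonian flow plus this error. Given a regular flow $A$, we add to it a corrector $c$ built from \eqref{cell}. The error field $v=u-A-c$ then has gradient exactly $\Omega-J(Q,\nabla A)$ inside the particle. The viscous dissipation of $v$ plays the role of the micropolar damping. A relative energy inequality, a tool used for small bodies in \cite{BN}, bounds $v$ by its initial size plus $O(\ep^{d/2}\beta\vt)$; see Theorem \ref{relative}. This suffices only if the initial error is $o(\ep^{d/2})$.

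The second idea is to use the energy inequality on a time window, so that a bound for a field becomes a bound for its gradient. We use it to find a time at which the high frequencies of $v$ are much smaller than the previous bound for $v$. At that time we move the low frequencies of $v$ into $A$ and restart. Each restart halves the error, and the windows and the changes of $A$ are summable. So any small error is reduced to $O(\ep^{d/2}\beta\vt)$ in a short time; see Theorem \ref{restart}. The splitting of frequencies goes back to Schonbek \cite{Sc}, and the iteration is in the spirit of Moser \cite{Mo} and of Avellaneda and Lin \cite{AL}. Finally, any time at which $u$ is bounded in $H^1$ can be used to start the iteration.

\subsection{Organization of this paper}
Section \ref{prelim} fixes the notation and recalls the classical facts we need. Section \ref{proofs} constructs the corrector, carries out the iteration and proves the results above.

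\section{Mathematical preliminaries}\label{prelim}

\subsection{Summary of notations}\label{notation}
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and product of $L^2(D)$. The norm $\|\cdot\|_\rho$ uses the density at the time under consideration. Gradients are the matrices $(\nabla A)_{jk}=\partial_kA_j$, and $B_a$ is the ball of radius $a$ about $0$. For $k\geq1$, $P_k$ is the Fourier projection onto $|\xi|\leq k$. We fix a radial function $\zeta\in C_c^\infty(B_1)$ equal to $1$ near $\overline{B_{1/2}}$, and we put
\[
r=\beta\vt\,\ep^{d/2}.
\]
Note that $\ep^{5/2}\leq r\leq\ep^{d/2}\leq\ep\leq\vt$. Since $J$ is linear in $G$,
\begin{equation}\label{lip}
|\Er_A-\Er_{A'}|\leq C\|A-A'\|_{W^{1,\infty}} .
\end{equation}

\subsection{Review of results}
For $w\in H^1(D)$ we have
\begin{equation}\label{local}
\|w\|_{L^2(S_t)}\leq C\vt\,\|w\|_{H^1}.
\end{equation}
For $d=3$ this follows from H\"older's inequality and $H^1\subset L^6$. For $d=2$, use $\|w\|_{L^q}\leq C\sqrt q\,\|w\|_{H^1}$ with $q=|\log\ep|$. Since $\ep$ is small and $\beta\vt^2\leq\vt$, it follows that
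\begin{equation}\label{norms}
\|w\|^2\leq2\|w\|_\rho^2+C\vt^2\|\nabla w\|^2,\qquad \|w\|_\rho^2\leq\|w\|^2+C\vt\|w\|_{H^1}^2 .
\end{equation}
In particular,
\begin{equation}\label{split}
\|w-P_kw\|_\rho\leq C\big(k^{-1}+\vt^{1/2}\big)\|w\|_{H^1},\qquad\|P_kw\|_{H^6}\leq Ck^6\|w\| .
\end{equation}
If $w=b+\Lambda(x-h)$ on $S_t$, then scaling and the equivalence of norms on affine fields give
\begin{equation}\label{affine}
|\Lambda|\leq C\ep^{-d/2}\|\nabla w\|,\qquad |b|+\ep|\Lambda|\leq C\ep^{-d/2}\vt\,\|w\|_{H^1}.
\end{equation}

Next we collect standard properties of the Navier--Stokes equations.

\begin{Theorem}\label{classical}
Let $A$ be a regular flow of size $K$ on $[s,T']\subset[0,T]$.
\begin{enumerate}
\item[(a)] We have $\|A\|_{W^{3,\infty}}+\|\partial_tA\|_{W^{2,\infty}}\leq C_K$ for a.e.\ $t$. If $z$ is solenoidal and $\|z\|_{H^6}\leq1/C_K$, then the flow with value $A(s)+z$ at time $s$ is regular on $[s,T']$ and stays within $C_K\|z\|_{H^6}$ of $A$ in $H^6$.
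\item[(b)] If $A'$ is another regular flow of size $K$ on $[s,T']$, then
\[
\|(A-A')(t)\|_{W^{1,\infty}}\leq C_K(t-s)^{-3/2}\|(A-A')(s)\| .
\]
\end{enumerate}
Furthermore, for each $M$ there is $\tau_M>0$, equal to $T$ if $d=2$, such that:
\begin{enumerate}
\item[(c)] Every solenoidal $a\in H^6$ with $\|a\|_{H^1}\leq M$ is the value at time $s$ of a regular flow $A$ on $[s,\min\{s+\tau_M,T\}]$. Its size depends only on $M$ and $\|a\|_{H^6}$, and
\[
\|A(t)\|_{H^6}\leq C_M(t-s)^{-5/2},\qquad\|\nabla A(t)\|_{L^\infty}\leq C_M(t-s)^{-3/4}.
\]
\end{enumerate}
\end{Theorem}

\begin{proof}
The equation bounds $\partial_tA$ in $H^4\subset W^{2,\infty}$. The difference $w$ of two flows $A,A'$ satisfies, for $0\leq j\leq6$,
\[
\frac{d}{dt}\|w\|_{H^j}^2+\nu\|\nabla w\|_{H^j}^2\leq C\big(\|A\|_{H^6}^2+\|A'\|_{H^6}^2\big)\|w\|_{H^j}^2 .
\]
The case $j=6$ and a continuation argument give (a). To get (b), multiply by $\gamma^j(t-s)^j$ with $\gamma$ small, sum over $j\leq3$, and use $H^3\subset W^{1,\infty}$. Part (c) is the classical $H^1$ theory with its smoothing estimates $\|A(t)\|_{H^j}\leq C_M(t-s)^{-(j-1)/2}$; see for example \cite{RRS,Te}. The last bound follows from these and $\|\nabla A\|_{L^\infty}^2\leq C\|A\|_{H^2}\|A\|_{H^3}$.
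\end{proof}

The minimizer $Z=Z[E]$ is unique up to a constant, and
\begin{equation}\label{EL}
\int_{\RR^d}\nabla Z:\nabla\varphi=0\quad\text{for all solenoidal }\varphi\in H^1(\RR^d)\text{ that are rigid on }S .
\end{equation}
Thus $Z$ is an exterior Stokes flow with finite Dirichlet integral and no net force. By the far field expansion of such flows \cite[Section V.3]{Ga}, the constant can be chosen so that
\begin{equation}\label{far}
|Z(y)|+|y|\,|\nabla Z(y)|\leq C|E|\,|y|^{1-d},\qquad |y|\geq1 .
\end{equation}
With this choice $Z[E]$ and $L[E]$ are linear in $E$. We need a compactly supported version at scale $\ep$.

\begin{Theorem}\label{truncated}
There is a solenoidal field $Z_\ep[E]\in H^1_0(B_1)$, linear in $E$ and equal to $\ep Z[E](x/\ep)$ on $B_{1/2}$, such that for $|E|\leq1$
\[
\|\nabla Z_\ep\|\leq C\ep^{d/2},\qquad\|Z_\ep\|_{L^3}\leq C\ep,\qquad\|Z_\ep\|+\big\||x|\nabla Z_\ep\big\|\leq C\vt\ep^{d/2}.
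\]
Moreover, $|\langle\nabla Z_\ep,\nabla\varphi\rangle|\leq C\ep^d\|\varphi\|_{H^1(B_2)}$ for every solenoidal $\varphi$ that is rigid on $\ep S$.
\end{Theorem}

\begin{proof}
Let $z=\ep Z(\cdot/\ep)$. The function $\nabla\zeta\cdot z=\dv(\zeta z)$ has mean zero, is supported in the annulus $B_1\setminus\overline{B_{1/2}}$, and is $O(\ep^d)$ by \eqref{far}. Bogovski\u\i's operator \cite[Section III.3]{Ga} gives a field $b$ in $H^1_0$ of the annulus with $\dv b=\nabla\zeta\cdot z$ and $\|b\|_{H^1}\leq C\ep^d$. Put $Z_\ep=\zeta z-b$. The three bounds follow from \eqref{far} by scaling; the logarithm for $d=2$ comes from $\int_{1<|y|<1/\ep}|y|^{-2}dy$. We also have $\|\nabla(Z_\ep-z)\|_{L^2(\RR^d)}\leq C\ep^d$.

The same cutoff procedure gives a solenoidal $\tilde\varphi\in H_0^1(B_2)$ that equals $\varphi$ on $B_1$ and has norm at most $C\|\varphi\|_{H^1(B_2)}$. By \eqref{EL},
\[
\langle\nabla Z_\ep,\nabla\varphi\rangle=\int_{\RR^d}\nabla(Z_\ep-z):\nabla\tilde\varphi,
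\]
which proves the last claim.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{smooth} and \ref{lower}}\label{proofs}

Throughout this section $(u,h,Q)$ is a Leray solution.

\subsection{Preliminary results}
We first adapt a regular flow to the actual position and orientation of the particle.

\begin{Theorem}\label{corrector}
Let $A$ be a regular flow of size $K$ on $[s,T']$, and put $G=\nabla A(t,h)$ and $E=Q^TG^sQ$. There is a solenoidal field $c\in W^{1,\infty}(s,T';L^2)\cap L^\infty(s,T';H^1)$, linear in $A$ and supported in $|x-h|\leq1$, such that $V=A+c$ satisfies
\begin{equation}\label{Vrigid}
V=A(t,h)+\ep QL[E]+J(Q,G)(x-h)\qquad\text{on }S_t .
\end{equation}
It obeys the bounds
\begin{gather}
\|\nabla c\|\leq C_K\ep^{d/2},\qquad\|c\|_{L^3}\leq C_K\ep,\qquad\|c\|+\big\||x-h|\nabla c\big\|+\|c\|_\rho\leq C_Kr,\label{c1}\\
\|(\partial_t+h'\cdot\nabla)c\|\leq C_K\big(1+|h'|+|\Omega|\big)\vt\ep^{d/2},\label{c2}\\
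|\langle\nabla c,\nabla\varphi\rangle|\leq C_Kr\|\varphi\|_{H^1}\quad\text{for solenoidal }\varphi\text{ rigid on }S_t .\label{c3}
\end{gather}
\end{Theorem}

\begin{proof}
Let $g(y)=A(t,h+y)-A(t,h)-Gy$, which is solenoidal. Define the skew matrix field
\[
\Psi_{jk}(y)=\int_0^1\sigma^{d-2}\big(g_j(\sigma y)y_k-g_k(\sigma y)y_j\big)\,d\sigma .
\]
Then $\sum_k\partial_k\Psi_{jk}=\int_0^1\partial_\sigma\big(\sigma^{d-1}g_j(\sigma y)\big)d\sigma=g_j$. We set $c=c_1+c_2$, where
\begin{align*}
c_1(t,h+y)&=-\dv\big(\zeta(y/\ep)\Psi\big)=-\zeta(y/\ep)\,g-\ep^{-1}\Psi\,(\nabla\zeta)(y/\ep),\\
c_2(t,h+y)&=Q\,Z_\ep[E](Q^Ty).
\end{align*}
Both fields are solenoidal. On $S_t$ we have $A+c_1=A(t,h)+G(x-h)$, so \eqref{Vrigid} follows from \eqref{cell} and \eqref{J}.

By Taylor's formula and Theorem \ref{classical}(a),
\[
|g|+|y||\nabla g|\leq C_K|y|^2,\qquad \Big|\frac{d}{dt}\,g\Big|\leq C_K(1+|h'|)|y|^2,
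\]
where the time derivative is taken at fixed $y$. Hence $c_1$, which is supported in $|x-h|\leq\ep$, satisfies
\[
|c_1|+\ep|\nabla c_1|\leq C_K\ep^2,\qquad|(\partial_t+h'\cdot\nabla)c_1|\leq C_K(1+|h'|)\ep^2 .
\]
In particular $\|\nabla c_1\|\leq C_K\ep^{1+d/2}$. For $c_2$ we use Theorem \ref{truncated}. When we differentiate $c_2$ in time at fixed $y$, the derivative falls on $E$, with $|E'|\leq C_K(1+|h'|+|\Omega|)$, or on one of the two factors $Q$. The latter terms are bounded by $|\Omega|\,(|Z_\ep|+|y||\nabla Z_\ep|)$. This proves all the bounds except the one for $\|c\|_\rho$. For that one, note that $|c|=|V-A|\leq C_K\ep$ on $S_t$, so $\|c\|_\rho\leq\|c\|+C_K\beta^{1/2}\ep^{1+d/2}$.
\end{proof}

We now estimate the error field.

\begin{Theorem}\label{relative}
Let $s\in\TT$, let $A$ be a regular flow of size $K$ on $[s,T']$, and let $v=u-A-c$. If $\ep\leq\ep_0(K)$, then
\begin{equation}\label{Ev}
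\Er_A\leq C_K\big(\ep+\ep^{-d/2}\|v\|_{H^1}\big)\qquad\text{a.e.\ in }(s,T'),
\end{equation}
and for all $t\in\TT\cap[s,T']$
\begin{equation}\label{rel}
\|(u-A)(t)\|_\rho+\|v(t)\|_\rho+\|v\|_{L^2(s,T';H^1)}\leq\Gamma\,\big(\|(u-A)(s)\|_\rho+C_Kr\big).
\end{equation}
Here $\Gamma=C\exp\big(C\int_s^{T'}\|\nabla A\|_{L^\infty}d\tau\big)$, with $C$ independent of $K$.
\end{Theorem}

\begin{proof}
Write $N=\|v\|_{H^1}$. By \eqref{rigid} and \eqref{Vrigid}, $v$ is rigid on $S_t$, with gradient $\Omega-J(Q,G)$. So \eqref{affine} gives
\begin{equation}\label{kin1}
|\Omega-J(Q,G)|\leq C\ep^{-d/2}N,\qquad|h'-A(t,h)|\leq C_K\big(\ep+\ep^{-d/2}\vt N\big).
\end{equation}
This proves \eqref{Ev}. Since $\ep\leq\vt\leq1$, it also gives
\begin{equation}\label{kin2}
|h'|+|\Omega|\leq C_K\big(1+\ep^{-d/2}N\big),\qquad|h'|+\ep|\Omega|\leq C_K\big(1+\ep^{-d/2}\vt N\big).
\end{equation}

Let $D_t=\partial_t+u\cdot\nabla$. The field $V$ is admissible in \eqref{weak}, and
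\[
\Big[\tfrac12\|V\|_\rho^2\Big]_s^t=\int_s^t\langle\rho D_tV,V\rangle\,d\tau .
\]
To check this identity, write $\rho=1+(\rho-1)$. For the first part use $\langle u\cdot\nabla V,V\rangle=0$. For the second use the coordinates $x=h+\ep Qy$, in which $\rho$ is constant in time and $D_t$ is the time derivative. We add this identity to \eqref{energy} and subtract \eqref{weak} with $\Phi=V$. The result is
\[
\Big[\tfrac12\|v\|_\rho^2\Big]_s^t+\nu\int_s^t\|\nabla v\|^2d\tau\leq-\int_s^t\Big(\nu\langle\nabla V,\nabla v\rangle+\langle\rho(D_tV-f),v\rangle\Big)d\tau .
\]
The equation for $A$, tested with $v$, reads $\langle\partial_tA+A\cdot\nabla A-f,v\rangle+\nu\langle\nabla A,\nabla v\rangle=0$. Since $u-A=v+c$, the last integrand equals
\[
\nu\langle\nabla c,\nabla v\rangle+\langle(v+c)\cdot\nabla A,v\rangle+\langle D_tc,v\rangle+\langle(\rho-1)(D_tV-f),v\rangle=:I_1+I_2+I_3+I_4 .
\]

By \eqref{c3} and \eqref{c1},
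\[
|I_1|+|I_2|\leq\|\nabla A\|_{L^\infty}\|v\|^2+C_KrN .
\]
For $I_3$ we decompose
\[
D_tc=(\partial_t+h'\cdot\nabla)c+\Big(v+c+\big(A-A(t,h)\big)+\big(A(t,h)-h'\big)\Big)\cdot\nabla c .
\]
By \eqref{c1}, \eqref{c2}, \eqref{kin1} and \eqref{kin2}, the five contributions are bounded, in this order, by
\begin{align*}
C_K(1+\ep^{-d/2}N)\,\vt\ep^{d/2}\|v\|&\leq C_K(rN+\vt N^2),\\
\|v\|_{L^4}^2\|\nabla c\|&\leq C_K\vt N^2,\\
\|c\|_{L^3}\|\nabla c\|\,\|v\|_{L^6}&\leq C_KrN,\\
C_K\big\||x-h|\nabla c\big\|\,\|v\|&\leq C_KrN,\\
C_K(\ep+\ep^{-d/2}\vt N)\|\nabla c\|\,\|v\|&\leq C_K(rN+\vt N^2).
\end{align*}
For $I_4$ we differentiate \eqref{Vrigid} along $x=h+\ep Qy$. This gives $|D_tV|\leq C_K(1+|h'|+\ep|\Omega|)$ on $S_t$. Using $|\rho-1|\leq\beta$, \eqref{kin2}, \eqref{local} and $\beta\vt\leq1$, we obtain
\[
|I_4|\leq C_K\beta\,(1+\ep^{-d/2}\vt N)\,\ep^{d/2}\vt N\leq C_K(rN+\vt N^2).
\]

Now apply \eqref{norms} and Young's inequality. For $\ep\leq\ep_0(K)$ we find
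\[
\sum_{j=1}^4|I_j|\leq\frac\nu2\|\nabla v\|^2+\big(\nu+2\|\nabla A\|_{L^\infty}\big)\|v\|_\rho^2+C_Kr^2 .
\]
Gronwall's lemma, \eqref{norms} and the bound $\|c\|_\rho\leq C_Kr$ give \eqref{rel}.
\end{proof}

The next result is the central step. It turns an error that is merely small into one of size $r$, at the price of a short delay and a small change of the regular flow.

\begin{Theorem}\label{restart}
Given $K,\delta>0$, there are $\ep_0(K)>0$ and $\eta_*(K,\delta)>0$ with the following property. Let $\ep\leq\ep_0$, $s\in\TT$ and $s+\delta\leq T'\leq T$. Let $A$ be a regular flow of size $K$ on $[s,T']$ with $\|(u-A)(s)\|_\rho\leq\eta_*$. Then there are $s_*\in\TT\cap[s,s+\delta/2]$ and a regular flow $A_*$ of size $K+1$ on $[s_*,T']$ such that
\begin{gather}
\|(u-A_*)(s_*)\|_\rho\leq C_Kr,\label{re1}\\
\|\Er_{A_*}\|_{L^2(s_*,T')}+\ep^{-d/2}\|u-A_*\|_{L^2((s_*,T')\times D)}\leq C_K\beta\vt .\label{re2}
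\end{gather}
\end{Theorem}

\begin{proof}
All constants below refer to flows of size $K+1$ and do not depend on $n$. Let $C_1\geq1$ be the constant in the bound $\|c\|_\rho\leq C_1r$, and let $\eta_n=2^{-n}\eta_*$ with $\eta_*\leq1$. Starting from $(s_0,A_0)=(s,A)$, we construct times $s_n\in\TT$ and regular flows $A_n$ on $[s_n,T']$ such that
\begin{equation}\label{ind}
\|(u-A_n)(s_n)\|_\rho\leq\eta_n,\qquad s_n\leq s+\sum_{j<n}\eta_j^{1/8},
\end{equation}
and such that $A_n$ has size $K+C_2\sum_{j<n}\eta_j^{1/4}$. The constant $C_2=C_2(K)$ is determined below. We take $\eta_*$ so small that $\sum_{j\geq0}\eta_j^{1/8}\leq\delta/2$ and $C_2\sum_{j\geq0}\eta_j^{1/4}\leq1$. We stop at the first $n$ with $\eta_n\leq4C_1r$.

Suppose that $(s_n,A_n)$ is given and $\eta_n>4C_1r$. Then $\eta_n\geq\ep^{5/2}$, and therefore
\begin{equation}\label{scale}
\vt^{1/2}\leq C\ep^{5/16}\leq C\eta_n^{1/8}.
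\end{equation}
Let $c_n$ be the corrector of $A_n$ and $v_n=u-A_n-c_n$. By \eqref{rel},
\[
\sup_{t\in\TT\cap[s_n,T']}\|v_n(t)\|_\rho+\|v_n\|_{L^2(s_n,T';H^1)}\leq C_K\eta_n .
\]
Hence the window $(s_n,s_n+\eta_n^{1/8})$ contains a time $s_{n+1}\in\TT$ at which $w=v_n(s_{n+1})$ satisfies
\[
\|w\|_\rho\leq C_K\eta_n,\qquad\|w\|_{H^1}\leq C_K\eta_n^{15/16}.
\]
By \eqref{norms} and \eqref{scale}, we also have $\|w\|\leq C_K\eta_n$. Put $k=\eta_n^{-1/8}$ and $z=P_kw$, which is solenoidal. From \eqref{split} and \eqref{scale} we get
\[
\|z\|_{H^6}\leq C_K\eta_n^{1/4},\qquad\|w-z\|_\rho\leq C_K\eta_n^{17/16}.
\]

Let $A_{n+1}$ be the flow with value $A_n(s_{n+1})+z$ at time $s_{n+1}$. For small $\eta_*$, Theorem \ref{classical}(a) shows that it is regular on $[s_{n+1},T']$ and within $C_2\eta_n^{1/4}$ of $A_n$ in $H^6$. This determines $C_2$. At time $s_{n+1}$ we have $u-A_{n+1}=c_n+(w-z)$. Thus, if $C_K\eta_*^{1/16}\leq1/4$,
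\[
\|(u-A_{n+1})(s_{n+1})\|_\rho\leq C_1r+C_K\eta_n^{17/16}\leq\frac{\eta_n}4+\frac{\eta_n}4=\eta_{n+1}.
\]
This completes the induction.

Since $r>0$, the construction stops, and the last pair $(s_*,A_*)$ satisfies \eqref{re1}. Applying Theorem \ref{relative} to that pair, and using \eqref{c1}, gives \eqref{re2}.
\end{proof}

\subsection{Proofs of main results}

\begin{proof}[Proof of Theorem \ref{smooth}]
Estimate \eqref{smooth1} follows from \eqref{Ev} and \eqref{rel} with $s=0$ and $A=W$.

For \eqref{smooth2}, apply Theorem \ref{restart} with $s=0$, $T'=T$ and $A=W$. By \eqref{re1} and \eqref{rel}, $\|(A_*-W)(s_*)\|_\rho\leq C_K(\eta+r)$. Both flows are bounded, $\rho=1$ outside the particle, and the particle has volume $O(\ep^d)$. Therefore
\[
\|(A_*-W)(s_*)\|\leq C_K(\eta+r+\ep^{d/2})\leq C_K(\eta+\beta\vt).
\]
Since $s_*\leq\delta/2$, Theorem \ref{classical}(b) gives $\|A_*-W\|_{W^{1,\infty}}\leq C_{K,\delta}(\eta+\beta\vt)$ on $[\delta,T]$. We conclude by \eqref{lip} and \eqref{re2}.
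\end{proof}

\begin{proof}[Proof of Corollary \ref{orbits}]
The map $(X,R)\mapsto\big(W,J(R,\nabla W)R\big)$ is Lipschitz on $\RR^d\times SO(d)$, uniformly in $t$. The pair $(h,Q)$ solves the same system up to an error $C\Er_W$. So Gronwall's lemma gives
\[
\sup_{[0,T]}\big(|h-X|+|Q-R|\big)\leq C_K\|\Er_W\|_{L^1(0,T)}.
\]
The second claim now follows from \eqref{smooth1}. For the first, use \eqref{smooth1} on $(0,\delta)$ and \eqref{smooth2} on $(\delta,T)$ to get
\[
\|\Er_W\|_{L^1(0,T)}\leq C\delta^{1/2}+C_{K,\delta}(\beta\vt+\eta).
\]
Let $\ep\to0$ and then $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\beta\ep^d\leq1$, the norm $\|f\|_\rho$ is bounded. So \eqref{energy} and \eqref{norms} give
\[
\int_0^T\|u\|_{H^1}^2\,dt\leq E_1=E_1(E_0).
\]
Choose $M$ with $E_1/M^2\leq\delta/2$. Divide $(0,T)$ into equal intervals $I_j=((j-1)\tau,j\tau)$ with $\tau\leq\min\{\tau_M/3,\delta/4\}$. Call $I_j$ \emph{good} if $j\geq3$ and $I_{j-2}$ contains a time $s\in\TT$ with $\|u(s)\|_{H^1}\leq M$. By Chebyshev's inequality, the other intervals have total length at most $2\tau+E_1/M^2\leq\delta$. Let $I$ be the union of the good intervals.

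Fix a good $I_j$ and such a time $s$. For $k\geq1$, let $A^k$ be the flow on $[s,j\tau]$ with $A^k(s)=P_ku(s)$. Pick $s'\in\TT$ in the middle third of $I_{j-1}$. By Theorem \ref{classical}(c), $A^k$ is regular on $[s,j\tau]$, with a size depending on $M$ and $k$. In addition, $\int_s^{j\tau}\|\nabla A^k\|_{L^\infty}\leq C_M$, and $A^k$ has size $K=K(M,\tau)$ on $[s',j\tau]$. These last two bounds do not depend on $k$. For $\ep\leq\ep_0(M,k)$, estimates \eqref{rel} and \eqref{split} therefore give
\[
\|(u-A^k)(s')\|_\rho\leq C_M\big(k^{-1}+\vt^{1/2}\big)+C_{M,k}\,\ep^{d/2}.
\]
We choose first $k$ and then $\ep_0$ so that the right side is at most $\eta_*(K,\tau/3)$. These choices depend only on $E_0$ and $\delta$. Theorem \ref{restart}, applied on $[s',j\tau]$, yields a regular flow $A_*$ whose interval of definition contains $I_j$. We set $A=A_*$ on $I_j$. Summing \eqref{re2} over the good intervals proves \eqref{main2}.

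If $d=2$, then $\tau_M=T$ and one step suffices. Take $M^2=3E_1/\delta$, a time $s\in\TT\cap(0,\delta/3)$ with $\|u(s)\|_{H^1}\leq M$, and $s'\in\TT\cap(\delta/2,2\delta/3)$. The same argument on $[s,T]$, with $\delta/3$ in Theorem \ref{restart}, gives \eqref{main2} with $I=(\delta,T)$.

It remains to replace $A$ by $\bar u$. Let $\lambda=\sqrt\ep$. Since $\theta$ is even,
\[
\|\bar u-A\|_{W^{1,\infty}}\leq C\lambda^{-1-d/2}\|u-A\|+C\lambda^2\|A\|_{W^{3,\infty}} .
\]
We have $\lambda^{-1-d/2}\leq\ep^{-d/2}$ because $d\geq2$. So by \eqref{main2}, the right side has $L^2(I)$ norm at most $C\beta\vt$. Now \eqref{lip} gives \eqref{main1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{measure}]
Fix $\delta>0$. Every subsequence has a further subsequence along which the set $I$ of Theorem \ref{main} is constant and, by \eqref{main2}, $A(t)\to W(t)$ in $L^2(D)$ for a.e.\ $t\in I$. Since $\|A(t)\|_{H^6}\leq C$, we get $\|W(t)\|_{H^6}\leq C$ a.e.\ on $I$. Interpolation and dominated convergence give $A\to W$ in $L^2(I;W^{1,\infty})$. Hence $\|\Er_W\|_{L^2(I)}\to0$ by \eqref{lip} and \eqref{main2}. As $\delta$ is arbitrary, both claims follow.
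\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Since $\beta\geq2$, the assumption $\beta\ep\leq c_0$ makes $\ep$ small. Apply Theorem \ref{relative} with $s=0$ and $A=0$, so that $c=0$ and $v=u$. Together with \eqref{Ev}, it gives
\begin{equation}\label{apriori}
\sup_{\TT}\|u\|_\rho+\|u\|_{L^2(0,T;H^1)}\leq C\beta\ep^{5/2},\qquad|h|+|Q-\mathrm{Id}|\leq C\beta\ep .
\end{equation}
For small $c_0$ it follows that $S_t\subset B_1$ and $Q_{11}\geq1/2$.

Let $a=\ep/4$ be the radius of the particle, and write $\Omega y=\omega\wedge y$. We test \eqref{weak} with the truncated rotlet
\[
\Phi=\zeta(y)\min\{1,(a/|y|)^3\}\;e_3\wedge y,\qquad y=x-h(t).
\]
It is solenoidal and rigid on $S_t$, and it satisfies
\[
\partial_t\Phi=-h'\cdot\nabla\Phi,\qquad\|\nabla\Phi\|\leq C\ep^{3/2},\qquad\|\Phi\|_\rho\leq C\beta^{1/2}\ep^{5/2}.
\]
The distribution $-\Delta\Phi$ is the surface density $3\,e_3\wedge n$ on $|y|=a$, plus a smooth field of size $O(\ep^3)$ supported where $\nabla\zeta\neq0$. Hence
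\[
\langle\nabla u,\nabla\Phi\rangle=8\pi a^3\omega_3+O\big(\ep^3\|u\|\big).
\]
Since $f$ is a gradient and equals $e_2$ on $S_t$,
\[
\langle\rho f,\Phi\rangle=(\beta-1)\int_{\{|y|<a,\ y\cdot Qe_1>0\}}y_1\,dy=\frac\pi4(\beta-1)a^4Q_{11}\geq\frac{\pi}{16}\beta a^4 .
\]

We now bound the inertial terms. By \eqref{apriori} and $\beta\ep\leq1$, we have $|\langle\rho u,\Phi\rangle|\leq C\beta^{3/2}\ep^5\leq C\beta\ep^{9/2}$ on $\TT$. By \eqref{local} and \eqref{affine},
\begin{align*}
|\langle\rho u,(u-h')\cdot\nabla\Phi\rangle|&\leq\big(\|u\|_{L^4}^2+|h'|\,\|u\|\big)\|\nabla\Phi\|+C\beta\|u\|_{L^2(S_t)}\,\ep^{5/2}|\Omega|\\
&\leq C\ep\|u\|_{H^1}^2 .
\end{align*}
The time integral of this term is at most $C\beta^2\ep^6\leq C\beta\ep^5$.

Choose $s<t$ in $\TT\cap(T/2,T)$ with $t-s\geq T/4$. Then \eqref{weak} gives
\[
8\pi\nu a^3\int_s^t\omega_3\,d\tau\geq\frac{\pi T}{64}\,\beta a^4-C\beta\ep^{9/2}.
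\]
For small $\ep$, the last term is at most half of the preceding one. Dividing by $a^3$ and decreasing $c_0$ if necessary completes the proof.
\end{proof}

\end{document}
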